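\documentclass{amsart}

\usepackage{amsmath,amssymb,combelow,enumitem,hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{claim}[subsection]{Claim}
\newtheorem{remark}[subsection]{Remark}

\def\BC{{\mathbb{C}}}
\def\BN{{\mathbb{N}}}
\def\BQ{{\mathbb{Q}}}
\def\BS{{\mathbb{S}}}
\def\BZ{{\mathbb{Z}}}
\def\CA{{\mathcal{A}}}
\def\CC{{\mathcal{C}}}
\def\CD{{\mathcal{D}}}
\def\CE{{\mathcal{E}}}
\def\CG{{\mathcal{G}}}
\def\CH{{\mathcal{H}}}
\def\CL{{\mathcal{L}}}
\def\CM{{\mathcal{M}}}
\def\CO{{\mathcal{O}}}
\def\CP{{\mathcal{P}}}
\def\CS{{\mathcal{S}}}
\def\CT{{\mathcal{T}}}
\def\CV{{\mathcal{V}}}
\def\fa{{\mathfrak{a}}}
\def\fc{{\mathfrak{c}}}
\def\fg{{\mathfrak{g}}}
\def\fl{{\mathfrak{l}}}
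\def\fn{{\mathfrak{n}}}
\def\fp{{\mathfrak{p}}}
\def\fu{{\mathfrak{u}}}
\def\fgl{{\mathfrak{gl}}}
\def\sx{{\mathsf{x}}}
\def\sy{{\mathsf{y}}}
\def\sz{{\mathsf{z}}}
\def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}}
\def\Ind{\mathrm{Ind}}
\def\Sym{\mathrm{Sym}}
\def\Tr{\mathrm{Tr}}
\def\comm{\mathrm{Comm}}
\def\semi{\textup{semi-nilp}}
\def\nilp{\textup{nilp}}
\def\tH{\widetilde{H}}

\begin{document}

\title{The integral $K$-theoretic Hall algebra of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the equivariant $K$-theoretic Hall algebra of the commuting stacks of $\fgl_n$ over the ring $\BZ[q_1^{\pm 1},q_2^{\pm 1}]$, with no nilpotency condition and no localization. It is an explicit shuffle algebra, and it has an explicit PBW basis. This solves a problem of Negu\cb{t}, and proves the torsion-freeness conjecture of Schiffmann--Vasserot and the freeness conjecture of P\u{a}durariu--Toda. The main step is to find generators of the derived category of the commuting stack and to compute their Ext algebras.
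\end{abstract}

\maketitle

\section{Introduction}

\subsection{}

A sheaf of length $n$ on the affine plane is the same thing as a pair of commuting $n\times n$ matrices up to conjugation. Such sheaves therefore form the stack
$$
\comm_n=\Big\{(X,Y)\in\fgl_n^{2}\ :\ [X,Y]=0\Big\}\Big/GL_n
$$
Let $T=\BC^*\times\BC^*$ rescale the two matrices, and write $R=\BZ[q_1^{\pm1},q_2^{\pm1}]$ for its representation ring. If $K_n$ is the Grothendieck group of $T$-equivariant coherent sheaves on $\comm_n$, then
$$
K=\bigoplus_{n=0}^\infty K_n
$$
is an $R$-algebra under the convolution product of \cite{SV}. Requiring that $Y$ be nilpotent, or that both $X$ and $Y$ be nilpotent, gives two more algebras. Direct images provide homomorphisms
\begin{equation}\label{eqn:maps}
K^{\nilp}\longrightarrow K^{\semi}\longrightarrow K\stackrel{\iota}\longrightarrow\CV
\end{equation}
where $\CV$ is an algebra of symmetric Laurent polynomials, recalled in Section \ref{sec:shuf}. We write $\iota$ also for the two composite maps to $\CV$. Over $\BQ(q_1,q_2)$, each of the three algebras becomes one half of quantum toroidal $\fgl_1$ (\cite{BS,FHHSY,FT,Shuf,SV}).

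\subsection{}

Much less was known over $R$. In \cite[Problem 1.3]{Int}, Negu\cb{t} asked for a description of the $R$-algebra $K$, and he answered the analogous question for $K^{\semi}$: the map $\iota$ identifies it with an explicit shuffle algebra $\CS\subset\CV$, which has a PBW basis. Jindal and Negu\cb{t} \cite{JN} extended the shuffle description to arbitrary quivers, again under a nilpotency condition.

For $K$ itself, even the absence of $R$-torsion was a conjecture (\cite[Conjecture 7.13]{SV}). P\u{a}durariu and Toda conjectured in \cite{PT1} that the $K$-theory of each quasi-BPS category (these are the building blocks of the derived category of $\comm_n$) is free over $R$. In \cite{PT2} they proved this for coprime rank and weight, modulo torsion. We settle all of these questions. Let $\dagger$ denote the involution of $\CV$ which exchanges $q_1$ and $q_2$.

\begin{theorem}\label{thm:main}
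The map $\iota$ is injective on $K$ and on $K^{\nilp}$. It induces isomorphisms of $R$-algebras
$$
K\xrightarrow{\sim}\CT\qquad\text{and}\qquad K^{\nilp}\xrightarrow{\sim}\CS\cap\CS^\dagger
$$
where $\CT\subset\CV$ is cut out by the divisibility conditions of Definition \ref{def:shuffle}.
\end{theorem}

\noindent In Section \ref{sec:pbw} we define explicit elements $\tH_{n,d}$ and $\bar H'_{n,d}$, for $(n,d)\in\BN\times\BZ$. Those with a given slope $d/n$ commute, and below we do not distinguish products which differ only in the order of such factors.

\begin{theorem}\label{thm:pbw}
The algebras $K$ and $K^{\nilp}$ are free over $R$, with the following bases:
\begin{align*}
\iota(K)&=\bigoplus_{\frac{d_1}{n_1}\leq\dots\leq\frac{d_k}{n_k}}R\cdot\tH_{n_1,d_1}*\dots*\tH_{n_k,d_k}\\
\iota(K^{\nilp})&=\bigoplus_{\frac{d_1}{n_1}\leq\dots\leq\frac{d_k}{n_k}}R\cdot\bar H'_{n_1,d_1}*\dots*\bar H'_{n_k,d_k}
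\end{align*}
\end{theorem}

\subsection{}

The algebras $K$ and $K^{\semi}$ agree once the elements $1-q_2^k$ are inverted. By symmetry, we also know $K$ once the elements $1-q_1^k$ are inverted. A free module is the intersection of these two localizations, so the whole difficulty is to prove that $K$ is free. We do this in the derived category of $\comm_n$, realized as a category $\CC_n$ of matrix factorizations.

For every convex lattice path $v$ from $(0,0)$ to a point $(n,d)$, we consider an object $\CE_v\in\CC_n$. Let $r$ be the number of primitive steps of $v$, and let $S_v\subset S_r$ be the group which permutes steps of equal slope.

\begin{theorem}\label{thm:cat}
Let $v,v'$ be convex paths with the same endpoints.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item $\Hom^\bullet(\CE_v,\CE_{v'})=0$ unless $v$ lies weakly below $v'$.
\item $\End^\bullet(\CE_v)\cong\BC[\sx_1,\sy_1,\sz_1,\dots,\sx_r,\sy_r,\sz_r]\rtimes S_v$, with $S_v$ in degree $0$.
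\item The shifts of the indecomposable summands of all the $\CE_v$ generate $\CC_n$ as a triangulated category. The classes of these summands, one for each $v$ and each irreducible representation of $S_v$, form an $R$-basis of $K_n$.
\end{enumerate}
\end{theorem}

\noindent The conjecture of \cite{PT1} follows, and so do the generation statement and the equivalence of categories proposed in \cite{PT2} for the coprime case (Corollary \ref{cor:bps}). Part (b) is a statement about cohomology. We do not claim that the underlying dg algebra is formal when $S_v$ is non-trivial.

\subsection{}

Theorems \ref{thm:main} and \ref{thm:pbw} use the results of \cite{Int} as input. Intersecting two localizations is a device which also appears in \cite[Proposition 4.4]{Int}.

The objects $\CE_v$ are, up to dimensional reduction and conventions, Hall products of objects studied in \cite{GN,PT1}; see \cite{BLM} for a recent $D$-module approach to generators of this kind. A semiorthogonal decomposition into quasi-BPS categories, which accounts for part (a) above, is due to P\u{a}durariu (\cite{P2}, see also \cite{PT1}). Our weight estimates follow the methods of \cite{HL,SVdB,Te}. Proposition \ref{prop:support}(a) is a form of the support lemma of \cite{PT2}. Proposition \ref{prop:support}(b) is modeled on the specialization argument of \cite{FHHSY,Shuf}, and Proposition \ref{prop:mackey} on the compatibility of product and coproduct in \cite{PT2}. A related decomposition, for the cocenter of the affine Hecke category, appears in \cite{LNY}. Finally, \cite{C} lists a paper in preparation by Cautis, P\u{a}durariu and Toda on the derived category of the commuting stack. We have not seen it, and it may overlap with Theorem \ref{thm:cat}.

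\section{The category of matrix factorizations}\label{sec:mf}

\subsection{}

Let $G=GL_n$ and $\fg=\fgl_n$. Let $D\subset B\subset G$ be the diagonal and upper triangular subgroups, let $\fn$ be the nilradical of the Lie algebra of $B$, and let $z_1,\dots,z_n$ be the weights of $D$ on $\BC^n$. Set $q_3=(q_1q_2)^{-1}$ and
$$
V=\fg^3=\{(X,Y,Z)\},\qquad W=\Tr\big(Z[X,Y]\big)
$$
The functions $X_{ij},Y_{ij},Z_{ij}$ have $T\times D$-weights $q_1z_j/z_i$, $q_2z_j/z_i$, $q_3z_j/z_i$, and we give them cohomological degrees $0,0,2$. A \textbf{factorization} is a graded $T\times G$-equivariant coherent sheaf on $V$, with an equivariant endomorphism $\partial$ of degree $1$ such that $\partial^2=W$. Let $\CC_n$ be the derived category of factorizations. It splits as $\bigoplus_{d\in\BZ}\CC_{n,d}$ according to the weight of the center of $G$.

A \textbf{shift} is a composition of cohomological shifts and twists by characters of $T$. We write $\Hom^\bullet$ for the direct sum of the Hom spaces over all shifts. The following result is known as dimensional reduction.

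\begin{theorem}[\cite{Hi,I}, {\cite[Theorem 2.3.3]{To}}]\label{thm:koszul}
The category $\CC_n$ is equivalent to the bounded derived category of $T$-equivariant coherent sheaves on the derived commuting stack, compatibly with shifts.
\end{theorem}

\noindent In particular, $\CC_n$ is idempotent complete, and $K_0(\CC_n)\cong K_n$ as $R$-modules.

\subsection{}\label{sub:facts}

We will use the following standard facts (see \cite{BFK,EP}), for $G$ as well as for its Levi subgroups.

\begin{itemize}[leftmargin=*]

\item Every object $F$ is isomorphic to a \textbf{minimal} free factorization $(\CO_V\otimes U_F,\partial)$, i.e.\ one for which $\partial$ vanishes at the origin. The finite-dimensional representation $U_F$ is the cohomology of the derived fiber of $F$ at the origin. Morphisms between free factorizations are computed by the $G$-invariants in the Hom complex. Hence $\Hom^\bullet(F,F')$ is finitely generated over $\CO(V)^G$.

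\item At any point of $W^{-1}(0)$, the derived fiber of $F$ is a $\BZ/2$-graded complex, whose cohomology is a subquotient of $U_F$. The \textbf{support} of $F$ is the set of points where this cohomology is non-zero. It is closed, it is contained in the critical locus of $W$ (the set of commuting triples), and it is invariant under $G$ and under independent rescalings of $X,Y,Z$. On a smooth subvariety of $W^{-1}(0)$, the cohomology sheaves of the restriction of $F$ have the same support as its fibers.

\item Derived pull-backs, push-forwards and local cohomology are computed by resolving the underlying sheaves. This produces a bounded complex of factorizations, which one then totalizes. The result is an iterated extension of the cohomology objects of that complex. Adjunction, base change and Grothendieck duality hold as they do for sheaves.

\end{itemize}

\subsection{}

For a cocharacter $\tau=(a_1,\dots,a_n)$ of $D$ and $F\in\CC_{n,d}$, let
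$$
|\tau|=\sum_{i<j}|a_i-a_j|,\qquad m_F(\tau)=|\tau|+\big(\text{the lowest }\tau\text{-weight of }U_F\big)
$$
with $m_F=+\infty$ if $F=0$. We abbreviate $m_F(k)=m_F(\tau_k)$, where $\tau_k=(1^k,0^{n-k})$. If $F\neq0$, then $m_F(0)=0$ and $m_F(n)=d$.

\begin{definition}
An object $F\in\CC_{n,d}$ is \textbf{semistable} if $m_F(k)\geq kd/n$ for all $0<k<n$. It is \textbf{stable} if all these inequalities are strict.
\end{definition}

\noindent Both conditions are preserved by shifts, cones and direct summands. The semistable objects form the ($T$-equivariant, graded) \textbf{quasi-BPS category} $\BS_{n,d}$ of \cite{PT1}. Up to permutation, any $\tau$ is a central cocharacter plus a non-negative combination of $\tau_1,\dots,\tau_{n-1}$, and $|\tau|$ is linear on such combinations. So for stable $F\neq 0$,
\begin{equation}\label{eqn:stable}
m_F(\tau)\geq\frac dn\sum_{i=1}^n a_i,\qquad\text{with equality if and only if }\tau\text{ is central}
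\end{equation}
The \textbf{width} of a representation of $\BC^*$ is its highest weight minus its lowest weight. Applying \eqref{eqn:stable} to $\pm\tau_k$ shows that, for stable $F\neq0$ and $0<k<n$,
\begin{equation}\label{eqn:width}
\text{the }\tau_k\text{-width of }U_F\text{ is less than }2k(n-k)
\end{equation}

\subsection{}

Given $n=n_1+\dots+n_r$, let $P\supset B$ be the corresponding parabolic subgroup and $L$ its Levi subgroup. Write $\fp=\fl\oplus\fu$ and $\delta=(\det\fu)^{-1}$. Using the maps $\fl^3/L\xleftarrow{q}\fp^3/P\xrightarrow{p}V/G$, define
$$
\Ind\,E=p_*(q^*E\otimes\delta),\qquad E_1*\dots*E_r=\Ind(E_1\boxtimes\dots\boxtimes E_r)
$$
This is the associative Hall product of \cite{P1}, twisted by $\delta$. We call $\tau$ \textbf{adapted} to $P$ if it is constant on each block and decreases strictly from each block to the next. In that case $\tau$ acts on $\delta$ with weight $-|\tau|$.

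\begin{lemma}\label{lem:adj}
Let $\tau$ be adapted to $P$, let $E$ be a factorization on $\fl^3$ on which $\tau$ acts with weight $e$, and let $F\in\CC_{n,d}$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item If $m_F(\tau)\geq e$, then restriction to $\fl^3$ gives an isomorphism
$$
\Hom^\bullet(F,\Ind\,E)\cong\Hom^\bullet(F|_{\fl^3},E\otimes\delta)
$$
If $m_F(\tau)>e$, then both sides vanish.
\item If $m_F(-\tau)>-e$, then $\Hom^\bullet(\Ind\,E,F)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By adjunction, $\Hom^\bullet(F,\Ind\,E)$ is computed by the Chevalley--Eilenberg complex
$$
\Big(\wedge^\bullet\fu^*\otimes\CO(\fp^3)\otimes U_F^*\otimes U_E\otimes\delta\Big)^L
$$
The $\tau$-weights of $U_F^*\otimes U_E\otimes\delta$ are at most $e-m_F(\tau)$. Those of $\wedge^\bullet\fu^*\otimes\CO(\fp^3)$ are non-positive, and the weight zero part is $\CO(\fl^3)$. This proves (a).

The relative dualizing complex of $p$ is a shift of $\delta^3\otimes\delta^{-1}$. Hence $\Hom^\bullet(\Ind\,E,F)$ is computed by a similar complex with coefficients in $U_F\otimes U_E^*\otimes\delta$. The $\tau$-weights of these coefficients are at most $-e-m_F(-\tau)$, which proves (b).
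\end{proof}

\subsection{}

We need one upper bound and one lower bound for widths. For the first, let $\CL\subset V$ be a $T\times P$-stable subspace, and let $E=(\CO_\CL\otimes U,\partial)$ be a $T\times P$-equivariant free factorization of $W|_\CL$. Let $F$ be its push-forward along $\CL/P\to V/G$. Fix a cocharacter $\sigma$ of $T\times D$. For $w\in S_n$, set
\begin{equation}\label{eqn:ell}
\ell_w=\min_{\mu\in wU}\sigma(\mu)+\sum_{\beta\in(V/w\CL)^*}\min(0,\sigma(\beta))-\sum_{\alpha\in w\fu}\min(0,\sigma(\alpha))
\end{equation}
where $\mu,\beta,\alpha$ run over weights, with multiplicity. Let $\ell=\min_w\ell_w$.

\begin{lemma}\label{lem:loc}
All $\sigma$-weights of $U_F$ are at least $\ell$. Moreover, let $A$ be either $0$ or the fixed subspace $V^\sigma$. Suppose that whenever $\ell_w=\ell$, the point $wP\in G/P$ is an isolated fixed point of $\sigma$, we have $A\subset w\CL$, and $\sigma$ has no zero weight on $V/w\CL$. Then the weight $\ell$ summand of $F|_A$ is an iterated extension of the objects
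\begin{equation}\label{eqn:piece}
(wE|_A)_{\mathrm{lowest}}\otimes\det(V/w\CL)^*_{<0}\otimes\det(\fg/w\fp)_{>0}\,[b-c]
\end{equation}
one for each such point $wP$. Here the subscripts refer to $\sigma$-weights, and $b,c$ are the dimensions of the two spaces whose determinants appear. This description is compatible with multiplication by $P$-invariant functions on $\CL$.
\end{lemma}

\begin{proof}
Regard $E$ as a factorization on $G/P\times V$ supported on $G\times^P\CL$, and let $\CG$ be its derived restriction to $G/P\times A$. Then $F|_A=R\Gamma(G/P,\CG)$. As a complex of sheaves, $\CG$ is the Koszul complex whose terms are associated to $U\otimes\wedge^\bullet(V/\CL)^*$.

Filter $R\Gamma$ by local cohomology along the Bia\l ynicki-Birula strata of $\sigma$ whose normal directions have positive weight. Let $C$ be a fixed component, with normal bundle $N_{>0}\oplus N_{<0}$. As in \cite{HL,Te}, the local cohomology along its stratum has a filtration, finite in each weight, with associated graded
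$$
R\Gamma\Big(C,\ \CG|_{C\times A}\otimes\det N_{>0}\otimes\Sym^\bullet(N_{>0}\oplus N_{<0}^*)\Big)[-\mathrm{rk}\,N_{>0}]
$$
We may read off the weights at any point $wP\in C$. They are at least $\ell_w$, and only $\Sym^0$ can contribute to weight $\ell_w$. This gives the first statement.

At a point $wP$ as in the second statement, the cohomology objects of $\CG$ are $wE|_A\otimes\wedge^j(V/w\CL)^*$, in degree $-j$. The lowest weight occurs only for $j=b$, which gives \eqref{eqn:piece}. Every step is functorial in $E$.
\end{proof}

\begin{lemma}\label{lem:width}
Let $\BC^*$ act on a vector space $A$ with non-zero weights, whose absolute values add up to $\eta$. Let $C$ be an equivariant $\BZ/2$-graded complex of finite free $\CO(A)$-modules. Suppose that the origin is an isolated point of the support of $C$, and let $H$ be the stalk there of the cohomology of $C$. Then
$$
\mathrm{width}\,H^\bullet(C|_0)=\eta+\mathrm{width}\,H
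$$
and the highest weights of $H^\bullet(C|_0)$ and of $H$ have the same multiplicity.
\end{lemma}

\begin{proof}
The space $H$ is non-zero and finite-dimensional. The Koszul resolution of the origin gives a spectral sequence from $H\otimes\wedge^\bullet A^*$ to $H^\bullet(C|_0)$, all of whose differentials change the exterior degree. The highest weight space of $H\otimes\wedge^\bullet A^*$ is $H_{\mathrm{highest}}\otimes\det A^*_{>0}$. It lies in a single exterior degree, so it survives. The same holds for the lowest weight space.
\end{proof}

\section{The stable objects}\label{sec:stable}

\subsection{}

We first show that a stable object is detected by the locus where one of the three matrices is regular.

\begin{proposition}\label{prop:support}
Let $F\neq0$ be stable, and let $\Sigma$ be the set of matrices $Z$ such that $(0,0,Z)$ lies in the support of $F$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
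\item Every matrix in $\Sigma$ has a single eigenvalue.
\item The set $\Sigma$ contains a regular matrix.
\end{enumerate}
The same statements hold for the points $(X,0,0)$.
\end{proposition}

\begin{proof}
The set $\Sigma$ contains $0$. By rescaling, it contains the third component of every point in the support of $F$.

Suppose that $Z\in\Sigma$ commutes with a projector $\tau$ of rank $0<k<n$. We regard $\tau$ as a cocharacter conjugate to $\tau_k$. Let $\fg'\subset\fg$ be the sum of its non-zero weight spaces, and choose $\tau$-stable complements
$$
\fg'=\fa\oplus\ker(\mathrm{ad}\,Z|_{\fg'})=\fa'\oplus[\fg',Z]
$$
The affine space $A=\{(X,0,Z+Z'):X\in\fa,\ Z'\in\fa'\}$ has dimension $2k(n-k)$. The function $W$ vanishes on it, and $\tau$ acts on it with weights $\pm1$. By Lemma \ref{lem:width} and \eqref{eqn:width}, the point $(0,0,Z)$ cannot be isolated in the intersection of $A$ with the support of $F$. Points of this intersection with $Z'=0$ satisfy $[X,Z]=0$, and hence $X=0$. Therefore
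\begin{equation}\label{eqn:nearby}
Z+Z'\in\Sigma\quad\text{for some arbitrarily small non-zero }Z'\in\fa'
\end{equation}

If $Z$ has more than one eigenvalue, let $\tau$ be the projector onto a generalized eigenspace. Then $\fa'=0$, which contradicts \eqref{eqn:nearby}. This proves (a).

For (b), choose $Z\in\Sigma$ with $\dim[\fg,Z]$ maximal. If $Z$ is not regular, let $\tau$ be the projector onto one of its Jordan blocks. Extend $\fa'$ to a complement $\fa''$ of $[\fg,Z]$ in $\fg$. For small $Z'\in\fa'$, the space $[\fg,Z+Z']$ still surjects onto $\fg/\fa''$. If $Z'\neq0$, it also contains the non-zero element $[\tau,Z']\in\fa''$, so its dimension exceeds that of $[\fg,Z]$. This contradicts \eqref{eqn:nearby}.

The argument did not use the cohomological grading beyond its parity and the resulting invariance of the support. So it is symmetric in $X$ and $Z$.
\end{proof}

\subsection{}

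Consider the $B$-stable subspace
$$
\CH=\Big\{(X,Y,Z)\ :\ X,Y\in\BC\cdot\mathrm{Id}+\fn,\quad Z_{ij}=0\text{ for }i>j+1\Big\}\subset V
$$
on which $W$ vanishes. A sequence of integers $s=(s_0=0,s_1,\dots,s_n=d)$ is called \textbf{admissible} if
$$
\theta_k:=s_k-\frac{kd}n\in[0,1]\qquad\text{for all }0<k<n
$$
For such a sequence, let $\CE(s)\in\CC_{n,d}$ be the push-forward along $\CH/B\to V/G$ of
$$
\CO_\CH\otimes\chi_s,\qquad\text{where}\qquad\chi_s=\prod_{i=1}^nz_i^{s_i-s_{i-1}}\prod_{i<j}\frac{z_j}{z_i}
$$
If $\gcd(n,d)=1$, there is only one admissible sequence, and we write $\CE_{n,d}=\CE(s)$.

Let $\CH^\circ\subset\CH$ be the open subset where all the $B$-semi-invariant functions $Z_{k+1,k}$ are non-zero. Let $\CM^0\subset\CH^\circ$ be the affine space of triples with $X,Y\in\fn$ and $Z$ a traceless companion matrix. Thus $Z_{k+1,k}=1$, the entries $Z_{1n},\dots,Z_{n-1,n}$ are arbitrary, and all other entries of $Z$ vanish. Adding scalar matrices gives $\CM=\BC^3\times\CM^0$. On $\CH^\circ$, the first basis vector is cyclic for $Z$, and its iterates are adapted to the standard flag. It follows that
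\begin{equation}\label{eqn:slice}
\CH^\circ\cong(B/\BC^*)\times\CM
\end{equation}

\begin{proposition}\label{prop:hess}
Let $s$ be admissible.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item The object $\CE(s)$ is semistable. It is stable if $\gcd(n,d)=1$.
\item If $F\in\CC_{n,d}$ is stable, then restriction to $\CH^\circ$ gives an isomorphism
$$
\Hom^\bullet(F,\CE(s))\cong H^\bullet(\CM,F^\vee\otimes\chi_s)
$$
This space is non-zero if $F\neq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The weights of $(V/\CH)^*$ are
\begin{equation}\label{eqn:conormal}
q_1,\ q_2\ \ (n-1\text{ times each}),\qquad\frac{q_1z_i}{z_j},\ \frac{q_2z_i}{z_j}\ \ (i<j),\qquad\frac{q_3z_i}{z_j}\ \ (i+1<j)
\end{equation}
Apply Lemma \ref{lem:loc} to a cocharacter $\tau$ of $D$. Let $a_i=\tau(wz_i)$ and $\epsilon_k=a_k-a_{k+1}$. Summation by parts gives
\begin{equation}\label{eqn:chi}
\tau(w\chi_s)=\frac dn\sum_ia_i+\sum_k\theta_k\epsilon_k-\sum_{i<j}(a_i-a_j)
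\end{equation}
Since $2\min(0,y)-y=-|y|$, formula \eqref{eqn:ell} becomes
$$
\ell_w=\frac dn\sum_ia_i-|\tau|+\sum_k\Big(\theta_k\epsilon_k-\min(0,\epsilon_k)\Big)
$$
Each term in the last sum is non-negative, so $\CE(s)$ is semistable. In the coprime case $kd/n\notin\BZ$ for $0<k<n$, so semistability implies stability.

For (b), the space $\Hom^\bullet(F,\CE(s))$ is computed by the complex
$$
\Big(\wedge^\bullet\fn^*\otimes\CO(\CH)\otimes U_F^*\otimes\chi_s\Big)^D
$$
We claim that this complex does not change when all the $Z_{k+1,k}$ are inverted. Stability gives $m_F(k)\geq s_k$, so the $\tau_k$-weights of $U_F^*\otimes\chi_s$ are non-positive. The function $Z_{k+1,k}$ has $\tau_k$-weight $1$, and $Z_{l+1,l}$ has $\tau_k$-weight $0$ for $l\neq k$. All other generators of $\wedge^\bullet\fn^*\otimes\CO(\CH)$ have non-positive $\tau_k$-weight. Hence no $D$-invariant monomial contains a negative power of $Z_{k+1,k}$, as claimed.

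The isomorphism now follows from \eqref{eqn:slice}. If $F\neq0$, then its support meets the affine variety $\CM$ by Proposition \ref{prop:support}(b), so the cohomology is non-zero.
\end{proof}

\subsection{}

Write $V=\BC^3\times\mathfrak{sl}_n^3$, and let $\sx,\sy,\sz$ be the coordinates on the first factor. We have $\CE_{n,d}=\CO_{\BC^3}\boxtimes\CE^0_{n,d}$ for a factorization $\CE^0_{n,d}$ on $\mathfrak{sl}_n^3$.

\begin{proposition}\label{prop:end}
If $\gcd(n,d)=1$, then $\End^\bullet(\CE_{n,d})=\BC[\sx,\sy,\sz]$.
\end{proposition}

\begin{proof}
Write $\CE=\CE_{n,d}$. By the K\"unneth formula and Proposition \ref{prop:hess}(b), it suffices to show that $H=H^\bullet(\CM^0,\CE^\vee)$ is one-dimensional.

Let $\sigma$ be the cocharacter of $T\times D$ with weights $-1,-1,2$ on $q_1,q_2,q_3$ and weight $2i$ on $z_i$. It preserves $\CM^0$. The coordinates $X_{ij},Y_{ij}$ on $\CM^0$ have weight $2(j-i)-1$, and $Z_{in}$ has weight $2(n-i)+2$. These weights are positive, and their sum is
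$$
\eta=4\Delta+2(n-1),\qquad\text{where }\Delta=\sum_{i<j}(j-i)
$$

We now bound the $\sigma$-weights of $U_\CE$. Write $\sigma(wz_i)=2a_i$, so that $(a_i)$ is a permutation of $(1,\dots,n)$, and let $\epsilon_k=a_k-a_{k+1}$. For every non-zero integer $y$,
$$
2\min(0,2y-1)+\min(0,2y+2)-\min(0,2y)=4\min(0,y)
$$
and the same identity holds with $\max$ in place of $\min$. Together with \eqref{eqn:conormal} and \eqref{eqn:chi}, this gives
$$
\ell_w=d(n+1)-2\Delta-2(n-1)+2\sum_k\Big(\theta_k\epsilon_k-\min(0,\epsilon_k+1)\Big)
$$
Likewise, Lemma \ref{lem:loc} for $-\sigma$ bounds the weights of $U_\CE$ from above by the maximum over $w$ of
$$
\ell^+_w=d(n+1)+2\Delta+2\sum_k\Big(\theta_k\epsilon_k-\max(0,\epsilon_k+1)\Big)
$$
We have $0<\theta_k<1$. So the $k$-th summand of $\ell_w$ is minimal, and that of $\ell_w^+$ is maximal, precisely when $\epsilon_k=-1$, and both then equal $-\theta_k$. Thus both extrema are attained only at $w=1$, and $\ell_1^+-\ell_1=\eta$. All the weights \eqref{eqn:conormal} are negative under $\sigma$, so the second part of Lemma \ref{lem:loc} applies with $A=0$. We conclude that $U_\CE$ has width at most $\eta$, and that its lowest weight has multiplicity one. In particular $\CE\neq0$, so $H\neq0$.

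Suppose that $(X,Y,Z)\in\CM^0$ lies in the support of $\CE$. Then $X$ and $Y$ commute with $Z$ and annihilate a cyclic vector of $Z$, so $X=Y=0$. By Proposition \ref{prop:support}(a), $Z$ is nilpotent. Hence $\CE^\vee|_{\CM^0}$ is supported at the origin of $\CM^0$. The cohomology of its fiber there is a subquotient of $U_\CE^*$. By Lemma \ref{lem:width}, $H$ has width $0$, and the fiber contains the highest weight of $U_\CE^*$ with multiplicity $\dim H$. Therefore $\dim H=1$.
\end{proof}

\section{The convex products}\label{sec:convex}

\subsection{}

A \textbf{path} from $(0,0)$ to $(n,d)$ is a sequence $v=((n_1,d_1),\dots,(n_r,d_r))$ of coprime pairs in $\BN\times\BZ$ with sum $(n,d)$. We identify it with a piecewise linear function on $[0,n]$, and call the partial sums its \textbf{vertices}. The path is \textbf{convex} if $d_1/n_1\leq\dots\leq d_r/n_r$. Define
$$
\CE_v=\CE_{n_1,d_1}*\dots*\CE_{n_r,d_r}
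$$
Associativity and Lemma \ref{lem:adj}(a) show that, for any path $v$,
\begin{equation}\label{eqn:vertices}
\Hom^\bullet(F,\CE_v)\neq0\quad\Rightarrow\quad m_F(k)\leq v(k)\text{ at every vertex }(k,v(k))
\end{equation}
The ring $\CP_v=\BC[\sx_b,\sy_b,\sz_b]_{1\leq b\leq r}$ acts on $E=\CE_{n_1,d_1}\boxtimes\dots\boxtimes\CE_{n_r,d_r}$, and hence on $\CE_v=\Ind\,E$. By Proposition \ref{prop:end}, we have $\End^\bullet(E)=\CP_v$.

\begin{proposition}\label{prop:mackey}
Let $v$ be convex. Then $m_{\CE_v}(k)\geq v(k)$ for all $k$. Moreover,
$$
\End^\bullet(\CE_v)=\bigoplus_{w\in S_v}\CP_v\cdot g_w
$$
is free over $\CP_v$ on elements $g_w$ of degree zero and trivial $T$-weight, which satisfy $g_wf=w(f)g_w$ for all $f\in\CP_v$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:loc} to $\CL=\fp^3$, the factorization $q^*E\otimes\delta$, and a cocharacter $\tau$ of $D$. Let $a_i=\tau(wz_i)$, and let $a^{(b)}$ be the part of $a$ in the $b$-th block. Each root $z_i/z_j$ of $\fu$ contributes
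$$
-(a_i-a_j)+3\min(0,a_i-a_j)-\min(0,a_i-a_j)=-|a_i-a_j|
$$
to $\ell_w$. Therefore, by \eqref{eqn:stable},
\begin{equation}\label{eqn:mackey}
\ell_w+|\tau|=\sum_{b=1}^rm_{\CE_{n_b,d_b}}(a^{(b)})\geq\sum_{i=1}^n\mu_ia_i,\qquad\text{where }\mu_i=v(i)-v(i-1)
\end{equation}
Equality holds if and only if $a$ is constant on each block. Since $\mu_1\leq\dots\leq\mu_n$, the right-hand side is smallest when $a$ is decreasing. Taking $\tau=\tau_k$ proves the first statement.

Now let $\tau$ be adapted to $P$, and let $e$ be the $\tau$-weight of $E$. Then $\ell_w+|\tau|\geq e$. Equality requires that $a$ be constant on blocks, and that $a_i\geq a_j$ whenever $\mu_i<\mu_j$. Steps of equal slope are equal, so this happens exactly when $w$ permutes the blocks by an element of $S_v$. The second part of Lemma \ref{lem:loc} thus applies with $A=\fl^3$.

For such a $w$, let $N=(\fg/w\fp)_{>0}$ and $c=\dim N$. We have $wE\cong E$, and
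$$
w\delta=\delta\otimes(\det N)^2,\qquad b=3c,\qquad\det(V/w\fp^3)^*_{<0}=(\det N)^{-3}[-2c]
$$
The last formula holds because $q_1q_2q_3=1$ and the entries of $Z$ have degree $2$. Hence \eqref{eqn:piece} is isomorphic to $E\otimes\delta$, with no shift, and $\CP_v$ acts on it through the permutation $w$.

By Lemma \ref{lem:adj}(a), $\End^\bullet(\CE_v)=\Hom^\bullet(\CE_v|_{\fl^3},E\otimes\delta)$. The ring $\End^\bullet(E)=\CP_v$ lies in even degrees, so all the resulting long exact sequences break into short ones. We obtain a filtration of the $\CP_v$-bimodule $\End^\bullet(\CE_v)$, whose quotients are the structure sheaves of the graphs of the elements of $S_v$ acting on $\BC^{3r}$. Two different graphs meet in codimension at least $3$ in each of them. So $\Hom$ and $\mathrm{Ext}^1$ between their structure sheaves vanish, and the filtration splits uniquely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cat}(a)]
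Suppose that $\Hom^\bullet(\CE_v,\CE_{v'})\neq0$. By \eqref{eqn:vertices} and Proposition \ref{prop:mackey}, we have $v\leq v'$ at every vertex of $v'$. Since $v$ is convex, it follows that $v\leq v'$ everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cat}(b)]
By Proposition \ref{prop:mackey}, we may take $g_1=1$, and $g_wg_{w'}$ is a scalar multiple of $g_{ww'}$. The main point is that these scalars do not vanish.

\begin{claim}\label{claim:swap}
If $v$ consists of two equal steps and $g$ corresponds to the transposition, then $g^2\neq0$.
\end{claim}

Suppose that $g^2=0$. Then $\End^\bullet(\CE_v)$ is commutative modulo the square-zero ideal $\CP_v\cdot g$. Let $\fc$ be the space of characteristic polynomials of $Z$. Let $\fc'\to\fc$ be the affine \'etale map parametrizing factorizations into two coprime monic polynomials of degree $n/2$. Then
$$
(V/G)\times_\fc\fc'=V'/L
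$$
where $V'$ consists of the triples in which $Z\in\fl$ has two blocks with disjoint spectra. By flat base change,
$$
\End^\bullet(\CE_v|_{V'})=\End^\bullet(\CE_v)\otimes_{\CO(\fc)}\CO(\fc')
$$
is also commutative modulo a square-zero ideal.

The pull-back of $\fp^3/P$ to $V'/L$ has two open and closed parts on which the invariant subspace is one of the two blocks of $Z$. They are $V'_\pm/L$, where $V'_\pm\subset V'$ is the locus on which $X$ and $Y$ are block upper, respectively lower, triangular. Thus $\CE_v|_{V'}$ has two direct summands
$$
F_\pm=\mathrm{pr}^*E\otimes\delta^{\pm1}\otimes\CO_{V'_\pm}
$$
where $\mathrm{pr}:V'\to\fl^3$ takes block diagonal parts.

On $V'$ we have $W=\mathrm{pr}^*W+Q$. Since $\mathrm{ad}\,Z$ is invertible on $\fu$, the function $Q$ is a perfect pairing between the upper and the lower off-diagonal blocks of $(X,Y)$. The Koszul factorization of $Q$ on $\wedge^\bullet(\fu\oplus\fu)$ is isomorphic both to $\CO_{V'_+}$ and to a shift of $\CO_{V'_-}\otimes\delta^{-2}$. Hence $F_+$ is isomorphic to a shift of $F_-$. It is non-zero, because its fiber at the point $(0,0,0\oplus\mathrm{Id})$ is the tensor product of a non-acyclic fiber of $E$ with $\wedge^\bullet(\fu\oplus\fu)$.

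The orthogonal idempotents $e_\pm$ which project onto $F_\pm$ can therefore be written as $e_+=\alpha\beta$ and $e_-=\beta\alpha$. In a commutative quotient they become equal, and hence zero. So $e_+$ lies in a square-zero ideal, which forces $e_+=0$. This contradiction proves Claim \ref{claim:swap}.

\medskip

Now let $v$ be any convex path, and write $g_i$ for $g_w$ when $w=(i,i+1)\in S_v$. By associativity and Claim \ref{claim:swap}, the two factors in positions $i,i+1$ provide an invertible endomorphism of $\CE_v$. It is a multiple of $g_i$, so we may rescale to get $g_i^2=1$. If $|i-j|>1$, then $g_i$ and $g_j$ commute, as they come from different factors of a Hall product. The scalar $(g_ig_{i+1})^3$ is conjugate to its inverse, so it is $\pm1$. Changing the signs of $g_2,g_3,\dots$ in turn makes all these scalars equal to $1$. The $g_i$ then generate a copy of $S_v$, and so $\End^\bullet(\CE_v)=\CP_v\rtimes S_v$.
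\end{proof}

\subsection{}

Let $A_v=\CP_v\rtimes S_v$. This algebra is Noetherian and has finite global dimension. It is positively graded by polynomial degree, which is a linear function of the cohomological degree and the $T$-weight. Up to shift, its indecomposable graded projective modules are $A_ve_\lambda$, where $e_\lambda\in\BC[S_v]$ is a primitive idempotent for the irreducible representation $\lambda$. Let $\CE_{v,\lambda}$ be the summand of $\CE_v$ cut out by $e_\lambda$. Let $\CD_v$ be the triangulated subcategory generated by the shifts of the $\CE_{v,\lambda}$, for all $\lambda$.

\begin{lemma}\label{lem:project}
For any $F\in\CC_{n,d}$ and any convex path $v$, there is an exact triangle $F'\to F\to F''$ with $F''\in\CD_v$ and $\Hom^\bullet(F',\CE_v)=0$.
\end{lemma}

\begin{proof}
The $A_v$-module $\Hom^\bullet(F,\CE_v)$ is finitely generated, since it is so over $\CO(V)^G$. Its projective cover is induced by a map from $F$ to a finite sum of shifts of the $\CE_{v,\lambda}$. Replacing $F$ by the fiber of this map replaces the module by a shift of its first syzygy. After finitely many steps the module becomes zero, and the octahedral axiom gives the required triangle.
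\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cat}(c)]
We prove generation by induction on $n$. Call $F\in\CC_{n,d}$ \textbf{null} if $\Hom^\bullet(F,\CE_v)=0$ for all convex paths $v$.

Let $F\in\CC_{n,d}$ be non-zero, and let $\Omega$ be the finite set of convex paths to $(n,d)$ which are everywhere at least $\min_km_F(k)$. By \eqref{eqn:vertices}, $\Hom^\bullet(F,\CE_v)=0$ for $v\notin\Omega$. Apply Lemma \ref{lem:project} to a minimal element $v$ of $\Omega$. By part (a), the resulting $F'$ has the same vanishing property with $\Omega$ replaced by $\Omega\setminus\{v\}$, which is again closed upward. Repeating this step, we see that $F$ is an iterated extension of objects in the categories $\CD_v$ and one null object. So we must show that null objects vanish.

\begin{claim}\label{claim:null}
Every null object is stable.
\end{claim}

Suppose that $F$ is null and not stable. Choose $0<k<n$ which minimizes $m_F(k)-kd/n$, and let $m=m_F(k)$. The minimum is non-positive. So the whole graph of $m_F$, including its endpoints, lies weakly above the line of slope $d/n$ through $(k,m)$.

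Let $L=GL_k\times GL_{n-k}$. The lowest $\tau_k$-weight summand of $F|_{\fl^3}$ is minimal and non-zero. It therefore admits a non-zero map to a skyscraper sheaf at the origin tensored with an irreducible representation of $L$. Hence
$$
\Hom^\bullet\big(F|_{\fl^3},(E_1\boxtimes E_2)\otimes\delta\big)\neq0
$$
for some $E_1\in\CC_{k,m}$ and $E_2\in\CC_{n-k,d-m}$. By the induction hypothesis, we may take $E_1=\CE_{v_1}$ and $E_2=\CE_{v_2}$ for convex paths $v_1,v_2$. Lemma \ref{lem:adj}(a) then gives $\Hom^\bullet(F,\CE_v)\neq0$, where $v$ is the concatenation of $v_1$ and $v_2$.

By \eqref{eqn:vertices}, all vertices of $v$ lie weakly above the line of slope $d/n$ through $(k,m)$. So the last slope of $v_1$ is at most $d/n$, and the first slope of $v_2$ is at least $d/n$. Thus $v$ is convex, which contradicts the fact that $F$ is null. This proves Claim \ref{claim:null}.

\medskip

If $\gcd(n,d)=1$, then null objects vanish by Claim \ref{claim:null} and Proposition \ref{prop:hess}(b). The remaining case follows from the next statement.

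\begin{claim}\label{claim:no stable}
If $\gcd(n,d)>1$, then every stable object of $\CC_{n,d}$ is zero.
\end{claim}

Let $v$ be the straight path to $(n,d)$, which has at least two steps. By \eqref{eqn:stable} and both parts of Lemma \ref{lem:adj}, there are no non-zero morphisms in either direction between stable objects and objects of $\CD_v$.

Let $F$ be semistable, and take the triangle $F'\to F\to F''$ of Lemma \ref{lem:project}. Objects of $\CD_v$ are semistable by Proposition \ref{prop:mackey}, so $F'$ is semistable. Every convex path other than $v$ has a vertex strictly below $v$. Hence $F'$ is null by \eqref{eqn:vertices}, and stable by Claim \ref{claim:null}. The triangle therefore splits. So every semistable object is the direct sum of a stable object and an object of $\CD_v$.

Choose $0<k<n$ with $kd/n\in\BZ$. Choose admissible sequences $s,s'$ which differ only in that $s_k=kd/n$ and $s'_k=s_k+1$. Let $Q$ and $Q'$ be the stable summands of $\CE(s)$ and $\CE(s')$. Multiplication by $Z_{k+1,k}$ defines, up to shift, a map
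$$
\psi:\CE(s')\longrightarrow\CE(s)
$$
The function $Z_{k+1,k}$ is invertible on $\CH^\circ$. So Proposition \ref{prop:hess}(b) shows that $\Hom^\bullet(F,\psi)$ is an isomorphism for every stable $F$. By the Yoneda lemma, the component $Q'\to Q$ of $\psi$ is an isomorphism.

Consider a point $(X,0,0)$ with $X$ regular. Over the open set where $X$ is regular, the map $G\times^B\CH\to V$ is a closed embedding, because the Springer resolution is an isomorphism over the regular nilpotent orbit. Near our point, $\CE(s)$ and $\CE(s')$ are thus trivial line bundles on the same closed subvariety (which may be empty). The map $\psi$ is multiplication by a function which vanishes where $Z=0$. It follows that $\psi$ induces the zero map on derived fibers at $(X,0,0)$.

Hence no such point lies in the support of $Q$, and $Q=0$ by Proposition \ref{prop:support}(b). This means that $\CE(s)\in\CD_v$, so $\Hom^\bullet(F,\CE(s))=0$ for every stable $F$. Proposition \ref{prop:hess}(b) now gives $F=0$, and proves Claim \ref{claim:no stable}.

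\medskip

We have shown that the $\CE_{v,\lambda}$ generate $\CC_n$, so their classes span $K_n$ over $R$. For linear independence, let $M_v$ be the Grothendieck group of finitely generated graded $A_v$-modules, modulo the relations $[M[1]]=-[M]$. It is a free $R$-module on the classes $[A_ve_\lambda]$. By the long exact sequence, $F\mapsto[\Hom^\bullet(F,\CE_v)]$ defines an additive map $K_n\to M_v$, semilinear with respect to $q_i\mapsto q_i^{-1}$. It sends $[\CE_{v,\lambda}]$ to $[A_ve_\lambda]$. By part (a), it kills $[\CE_{v',\lambda'}]$ unless $v'\leq v$. Given a non-trivial linear relation, we reach a contradiction by applying this map for a minimal $v$ which occurs in it.
\end{proof}

\begin{corollary}\label{cor:bps}
The $R$-module $K_0(\BS_{n,d})$ is free, of rank equal to the number of partitions of $\gcd(n,d)$. If $\gcd(n,d)=1$, then $\CE_{n,d}$ generates $\BS_{n,d}$, and $F\mapsto F\boxtimes\CE^0_{n,d}$ is an equivalence $\BS_{1,0}\xrightarrow{\sim}\BS_{n,d}$.
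\end{corollary}

\begin{proof}
Let $v$ be the straight path. If $F$ is semistable, then the object $F'$ of Lemma \ref{lem:project} is null by \eqref{eqn:vertices}, and hence zero. So $\BS_{n,d}=\CD_v$. The statements now follow from Theorem \ref{thm:cat}(c) and Proposition \ref{prop:end}.
\end{proof}

\section{The shuffle algebra}\label{sec:shuf}

\subsection{}

Following \cite{FHHSY}, the $R$-module $\CV=\bigoplus_{n\geq0}R[z_1^{\pm1},\dots,z_n^{\pm1}]^{\mathrm{sym}}$ is an algebra under
$$
f*f'=\Sym\left[\frac{f(z_1,\dots,z_n)f'(z_{n+1},\dots,z_{n+n'})}{n!\,n'!}\prod_{i\leq n<j}\zeta\left(\frac{z_i}{z_j}\right)\right]
$$
where $\Sym$ is the sum over all permutations of the variables, and
$$
\zeta(x)=\frac{(1-q_1x)(1-q_2x)(1-q_1q_2/x)}{1-x}
$$
Note that $\dagger$ respects this product. The homomorphism $\iota$ of \eqref{eqn:maps} pushes a class forward to $\fg^2$ and then restricts it to the origin.

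For a partition $\lambda=(n_1\geq\dots\geq n_k)$ of $n$, define
$$
\varphi_\lambda(f)=f(x_1,x_1q_2,\dots,x_1q_2^{n_1-1},\ \dots,\ x_k,x_kq_2,\dots,x_kq_2^{n_k-1})
$$
and
\begin{multline*}
\Pi_\lambda=\prod_{i=1}^k\prod_{s=1}^{n_i-1}\Big[(1-q_1q_2^s)(1-q_1q_2^{1-s})\Big]^{n_i-s}\\
\cdot\prod_{1\leq i<j\leq k}\prod_{a=1}^{n_i-1}\prod_{b=0}^{n_j-1}(x_iq_1-x_jq_2^{b-a})(x_jq_1-x_iq_2^{a-b-1})
\end{multline*}
Divisibility below is understood in $R[x_1^{\pm1},\dots,x_k^{\pm1}]$.

\begin{definition}\label{def:shuffle}
Let $\CT\subset\CV$ consist of those $f$ such that both $\varphi_\lambda(f)$ and $\varphi_\lambda(f^\dagger)$ are divisible by $\Pi_\lambda$, for every partition $\lambda$ of the number of variables.
\end{definition}

\noindent For comparison, the algebra $\CS$ of \cite[Definition 3.2]{Int} consists of those $f$ such that each $\varphi_\lambda(f)$ is divisible by
\begin{equation}\label{eqn:old}
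\Pi_\lambda\cdot\prod_{i=1}^k\prod_{s=1}^{n_i}(1-q_2^s)
\end{equation}
To match the formula given there, expand its factors $\zeta(q_2^s)$ and cancel.

\begin{theorem}[{\cite[Theorem 1.4]{Int}}; see also \cite{JN,VV}]\label{thm:semi}
The map $\iota$ induces an isomorphism $K^{\semi}\xrightarrow{\sim}\CS$.
\end{theorem}

\subsection{}

For $i\in\{1,2\}$ and an $R$-module $M$, let $M_{(i)}$ be the localization of $M$ in which all the elements $1-q_i^s$, $s\geq1$, are inverted. The ring $R$ is factorial, and $1-q_1^s$ is coprime to $1-q_2^{s'}$. Hence
\begin{equation}\label{eqn:intersect}
M=M_{(1)}\cap M_{(2)}\qquad\text{for every free }R\text{-module }M
\end{equation}

\begin{proposition}\label{prop:concentrate}
The maps \eqref{eqn:maps} induce isomorphisms
$$
K^{\semi}_{(2)}\xrightarrow{\sim}K_{(2)}\qquad\text{and}\qquad K^{\nilp}_{(1)}\xrightarrow{\sim}K^{\semi}_{(1)}
$$
\end{proposition}

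\begin{proof}
The locus where $Y$ is nilpotent is cut out by the coefficients of the characteristic polynomial of $Y$. These are $G$-invariant functions with $T$-weights $q_2,\dots,q_2^n$. Taking their Koszul homology defines a map $K_n\to K_n^{\semi}$. Its composition with the direct image, in either order, is multiplication by $\prod_{s=1}^n(1-q_2^s)$. This gives the first isomorphism. The second follows in the same way, using $X$.
\end{proof}

\begin{proposition}\label{prop:nilp}
The $R$-module $K^{\nilp}$ is free.
\end{proposition}

\begin{proof}
Let $Y$ be nilpotent, with $m_i$ Jordan blocks of size $i$. Its centralizer algebra surjects onto $\prod_i\fgl_{m_i}$ with nilpotent kernel. An element $X$ of the centralizer is nilpotent if and only if its image $\bar X$ is nilpotent. The Jordan types of $Y$ and $\bar X$ thus define a finite stratification of the nilpotent commuting variety. Each stratum is an affine bundle over $(T\times G)/G'$, where $G'$ is the stabilizer of $(Y,\bar X)$.

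Each stratum contains a bigraded module $\bigoplus_{i,j}\big(\BC[x,y]/(x^j,y^i)\big)^{m_{ij}}$. From this one sees that $G'$ is the semidirect product of $T\times\prod_{i,j}GL_{m_{ij}}$ with a unipotent group. By homotopy invariance \cite{Th} and d\'evissage, the equivariant $K_0$ of a stratum is the representation ring of $G'$, which is free over $R$. For the same reason, its equivariant $K_1$ equals $K_1(\BC)\cdot K_0$.

Classes in $K_1(\BC)\cdot K_0$ extend from an open subset, so the boundary maps $K_1\to K_0$ in the localization sequences vanish. Therefore $K_n^{\nilp}$ is an iterated extension of free $R$-modules.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The modules $K$ and $K^{\nilp}$ are free by Theorem \ref{thm:cat}(c) and Proposition \ref{prop:nilp}, so they embed in their localizations. By Theorem \ref{thm:semi} and Proposition \ref{prop:concentrate}, $\iota$ is therefore injective on both, and
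$$
\iota(K)_{(2)}=\CS_{(2)},\qquad\iota(K^{\nilp})_{(1)}=\CS_{(1)}
$$
Exchanging $X$ and $Y$ shows that both images are stable under $\dagger$. Thus \eqref{eqn:intersect} gives
\begin{equation}\label{eqn:images}
\iota(K)=\CS_{(2)}\cap(\CS^\dagger)_{(1)},\qquad\iota(K^{\nilp})=\CS_{(1)}\cap(\CS^\dagger)_{(2)}
\end{equation}

The second intersection contains $\CS\cap\CS^\dagger$. Conversely, $\iota(K^{\nilp})$ lies in $\CS$ and is stable under $\dagger$. So $\iota(K^{\nilp})=\CS\cap\CS^\dagger$.

By \eqref{eqn:old}, the first intersection contains $\CT$. Conversely, let $f\in\iota(K)\subset\CV$. Then $\Pi_\lambda$ divides the product of $\varphi_\lambda(f)$ with some factors $1-q_2^s$. Since $\Pi_\lambda$ is coprime to these factors, it divides $\varphi_\lambda(f)$. The same applies to $f^\dagger$, so $f\in\CT$.
\end{proof}

\section{The PBW basis}\label{sec:pbw}

\subsection{}

For $(n,d)\in\BN\times\BZ$, let $t=\gcd(n,d)$ and $a=n/t$. Define
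\begin{multline*}
u_{n,d}=\frac{(q_1-1)^n(q_2-1)^n}{(q_1^t-1)(q_2^t-1)}\\
\cdot\Sym\left[\frac{\prod_{i=1}^nz_i^{\lfloor\frac{id}n\rfloor-\lfloor\frac{(i-1)d}n\rfloor}\sum_{s=0}^{t-1}\prod_{j=t-s}^{t-1}\frac{z_{aj+1}}{q_3z_{aj}}}{\prod_{i=1}^{n-1}\left(1-\frac{z_{i+1}}{q_3z_i}\right)}\prod_{i<j}\zeta\left(\frac{z_i}{z_j}\right)\right]
\end{multline*}
Visibly $u_{n,d}^\dagger=u_{n,d}$. By \cite[Remark 4.2]{Int}, the element denoted there by $\bar P_{n,d}$ equals $(q_2^t-1)u_{n,d}$. Elements $u_{n,d}$ of the same slope commute (\cite{Shuf}).

Given a sequence $c=(c_t)_{t\geq1}$ of non-zero elements of $R$, define $H^c_{nt,dt}$ for coprime $(n,d)$ by
$$
1+\sum_{t=1}^\infty H^c_{nt,dt}\,x^t=\exp\left(\sum_{t=1}^\infty\frac{c_t\,u_{nt,dt}}t\,x^t\right)
$$
Let $\CA^c$ be the $R$-span of the products of these elements in non-decreasing order of slope. We need three choices of $c$:
$$
\begin{array}{c|c|c|c}
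c_t&1&q_2^t-1&(q_1^t-1)(q_2^t-1)\\ \hline
H^c_{n,d}&\tH_{n,d}&\bar H_{n,d}&\bar H'_{n,d}\\ \hline
\CA^c&\widetilde\CA&\bar\CA&\bar\CA'
\end{array}
$$
The last two families of elements are the ones with the same names in \cite{Int}.

\begin{theorem}[{\cite[Lemma 1.6]{Int}}]\label{thm:old pbw}
We have $\CS=\bar\CA$, and the ordered products of the $\bar H_{n,d}$ form a basis of this $R$-module.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:pbw}]
Let $\Lambda=R[h_1,h_2,\dots]$ be the ring of symmetric functions, with power sums $p_t$. For a fixed slope, the span of the products of the $H^c_{nt,dt}$ is the image of $\Lambda$ under $p_t\mapsto c_tu_{nt,dt}$. Rescaling the $p_t$ is invertible over $\BQ(q_1,q_2)$. So Theorem \ref{thm:old pbw} implies that the ordered products form a basis of $\CA^c$ for every $c$.

The substitution $p_t\mapsto(q_i^t-1)p_t$ sends $h(x)=\sum_th_tx^t$ to $h(q_ix)/h(x)$, so it preserves $\Lambda$. It is diagonal in the basis of products of power sums. In each degree, its determinant is therefore a product of factors $q_i^t-1$, and so it is an automorphism of $\Lambda_{(i)}$. Applying this to each slope gives
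$$
\widetilde\CA_{(2)}=\bar\CA_{(2)}=\CS_{(2)},\qquad\bar\CA'_{(1)}=\bar\CA_{(1)}=\CS_{(1)}
$$
Both $\widetilde\CA$ and $\bar\CA'$ are free and stable under $\dagger$. By \eqref{eqn:intersect} and \eqref{eqn:images},
$$
\widetilde\CA=\CS_{(2)}\cap(\CS^\dagger)_{(1)}=\iota(K),\qquad\bar\CA'=\CS_{(1)}\cap(\CS^\dagger)_{(2)}=\iota(K^{\nilp})\qedhere
$$
\end{proof}

\begin{remark}
One computes $u_{1,0}=1$ and $u_{2,0}=(1-q_1)(1-q_2)(1-q_1q_2)$, so that
$$
\tH_{2,0}=1-q_1q_2\left(1+\frac{z_1}{z_2}+\frac{z_2}{z_1}\right)+q_1q_2(q_1+q_2)
$$
By the Hilbert--Burch resolution, this is the image under $\iota$ of the structure sheaf of the commuting variety of $\fgl_2$. We have $\varphi_{(2)}(\tH_{2,0})=(1-q_1)(1-q_1q_2)=\Pi_{(2)}$, so this element lies in $\CT$ but not in $\CS$.
\end{remark}

\begin{remark}
Let $T'\subset T$ be a subtorus. Since $T/T'$ is a product of punctured lines, the localization sequence identifies the $T'$-equivariant $K$-theory of $\comm_n$ with $K_n\otimes_R\mathrm{Rep}(T')$. Theorem \ref{thm:pbw} therefore gives a basis for every $T'$. In particular, the non-equivariant Grothendieck group of coherent sheaves on $\comm_n$ is a free abelian group.
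\end{remark}

\end{document}
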